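# Critical epidemics on high-dimensional lattices: the height profile of a percolation cluster

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z_r$ be the number of vertices at chemical distance exactly $r$ from the origin in critical percolation on $\mathbb Z^d$. Equivalently, $Z_r$ is the number of individuals infected on day $r$ of a critical SIR epidemic. We consider the nearest-neighbour model with $d\ge 11$ and sufficiently spread-out models with $d>6$. We prove that $\mathbb E Z_r$ is bounded and converges, and that the rescaled process $(Z_r)$ converges to the Lamperti transform of a Brownian excursion. Yaglom's exponential law and the exact tail of the peak of the epidemic follow. The proof writes the profile as a time change of a breadth-first walk that measures the queue by its capacity.

## 1. Introduction

Put one individual at each site of $\mathbb Z^d$ and infect the origin on day $0$. An individual infected on day $r$ passes the disease to each susceptible neighbour independently with probability $p$, and is immune afterwards. Each edge is tried at most once, so the outbreak is the cluster of the origin in bond percolation. Let $\ell(x)$ be the length of a shortest open path from $0$ to $x$, and put
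$$S_r=\{x:\ell(x)=r\},\qquad B_r=\{x:\ell(x)\le r\},\qquad Z_r=|S_r|.$$
The epidemic curve $(Z_r)$ is the *height profile* of the cluster.

We take $p=p_c$ and write $|x|$ for the sup norm. The lattice is either nearest-neighbour or spread-out, with edges between points at distance at most $\varrho$. Our only assumption is
$$d>6,\qquad \tau(x):=\mathbb P(0\leftrightarrow x)\le C(1+|x|)^{2-d}.\tag{1}$$
It holds for the nearest-neighbour lattice when $d\ge11$ [11, 12], and for every $d>6$ when $\varrho$ is large [13].

Under (1) one expects $(Z_r)$ to behave like a critical branching process. Kozma and Nachmias [19] proved that $\mathbb E|B_r|\le Cr$, and remarked that they could not carry out their argument for spheres. The difficulty is that $Z_r$ is not monotone in the configuration, and estimates for balls do not exclude exceptional radii. We determine the behaviour of the spheres.

### 1.1. Weak convergence results

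**Theorem 1.** *Assume (1). There is $A\in[1,\infty)$ such that $\mathbb EZ_r\to A$. Moreover, for percolation with the same $p$ on a subgraph of the lattice, $\mathbb EZ_r$ is bounded uniformly in $r$ and in the subgraph.*

Let $\mathbf N$ be Itô's measure on positive Brownian excursions $\mathbf e$, normalised by $\mathbf N(\max\mathbf e>\eta)=1/\eta$. Given $\sigma>0$, let $Y$ be the solution of
$$Y(t)=\mathbf e\Big(\sigma^2\int_0^tY(s)\,ds\Big)$$
that leaves $0$ immediately.

**Theorem 2.** *Assume (1). There is $\sigma\in(0,\infty)$ such that for every $\eta>0$,*
$$n\,\mathbb P\Big(\big(n^{-1}Z_{\lfloor nt\rfloor}\big)_{t\ge0}\in\cdot\,,\ \max_rZ_r>\eta n\Big)\Longrightarrow \mathbf N\big(AY\in\cdot\,,\ A\max\mathbf e>\eta\big)\tag{2}$$
*as finite measures on the Skorokhod space $\mathbb D(\mathbb R_+)$.*

### 1.2. A single macroscopic outbreak

The constants $A$ and $\sigma$ govern the peak of an outbreak, its duration, and its size on a given day.

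**Corollary 3.** *Assume (1), and let $n\to\infty$.*

1. *$\mathbb P(\max_rZ_r>n)\sim A/n$.*
2. *$\mathbb P(Z_n>0)\sim 2/(\sigma^2n)$.*
3. *Given $Z_n>0$, the process $n^{-1}Z_{\lfloor n\cdot\rfloor}$ converges to $AY$ under $\mathbf N(\cdot\mid Y(1)>0)$. In particular, $Z_n/n$ converges to an exponential variable with mean $A\sigma^2/2$.*
4. *For $t_1,\dots,t_k>0$, $\;n^{1-k}\,\mathbb E\prod_iZ_{\lfloor nt_i\rfloor}\to A^k\,\mathbf N\big[\prod_iY(t_i)\big]$.*

### 1.3. Relation to other works and proof structure

Van der Hofstad and Nachmias [15, Theorem 4.1] bounded expected sphere sizes on finite graphs such as the hypercube, under hypotheses stronger than the triangle condition. Hulshof and Nachmias [16, Section 2] record as open whether the triangle condition suffices in that setting. Van der Hofstad and Holmes [14] derived Kolmogorov and Yaglom limits from convergence of $r$-point functions. Their theorem covers oriented percolation, the contact process and lattice trees, but its input was not available for unoriented percolation. Corollary 3(4) is that input at zero Fourier variable.

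Chatterjee, Chinmay, Hanson and Sosoe [7] found the limit law of the chemical distance. Blanc-Renaudie and Hutchcroft [5] proved convergence of the cluster as a measured metric space; see also [6]. Such limits describe ball volumes and the radius, so we claim no priority for Corollary 3(2). They do not control a single sphere or the largest sphere, and we do not use them.

Our strategy comes from Clancy's study of epidemics on critical configuration models [8], which builds on [2, 3, 17]. One writes the profile as a time change of a breadth-first walk. Convergence of the walk gives tightness of the profile and identifies each limit up to an initial delay. A soft estimate near the root then excludes the delay.

In [8] the walk is the length of the queue, and its convergence follows from a symmetry with depth-first search. The lattice has no such symmetry. We replace the length of the queue by its *capacity*, which is exactly a martingale. The main work is to show that both the queue length and the rate of quadratic variation are asymptotically proportional to the capacity.

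Several other ideas are borrowed. The martingale is modelled on Morris's conductance martingale for spanning forests [21], and a percolation capacity is studied in [4]. Our class of dominated laws extends the supremum over subgraphs in [19]. Lemma 8 adapts an argument of Aizenman and Newman [1], and Lemma 12 is a pattern theorem in the sense of Kesten [18]. Proposition 14 uses the limsup argument of Erdős, Feller and Pollard [9].

Section 2 states a general convergence theorem, which is proved in Section 4 after the preliminaries of Section 3. Section 5 verifies its hypotheses for percolation.

## 2. General Weak Convergence Results

Consider an almost surely finite random rooted tree with generation sizes $Z_r$. It is explored breadth-first, one vertex per step, in a filtration $(\mathcal G_k)$. Suppose that $N_r=Z_0+\dots+Z_{r-1}$ is a stopping time, and that $Z_r$ is integrable and measurable for $\mathcal F_r=\mathcal G_{N_r}$.

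Let $X$ be a nonnegative $(\mathcal G_k)$-martingale with uniformly bounded increments. Suppose that $X_0=1$ and that $X$ vanishes once the tree is exhausted. Put
$$[X]_k=\sum_{j\le k}(X_j-X_{j-1})^2,\qquad M_r=X_{N_r},\qquad V_r=[X]_{N_r}.$$

**Theorem 4.** *Suppose that for some $A>0$, $\sigma\ge0$ and $C<\infty$:*

- *(a) $\mathbb E|Z_r-AM_r|\to0$;*
- *(b) $\mathbb E|V_{r+1}-V_r-\sigma^2M_r|\to0$;*
- *(c) $n\,\mathbb P(\sup_r|Z_r-AM_r|>\varepsilon n)\to0$ for every $\varepsilon>0$;*
- *(d) $\mathbb P(Z_{r+m}>0\mid\mathcal F_r)\le CZ_r/m$ for all $r\ge0$ and $m\ge1$.*

*Then $\sigma>0$, the convergence (2) holds, and $n\,\mathbb P(Z_n>0)\to2/\sigma^2$.*

Condition (b) is an approximate discrete Lamperti equation. No independence between subtrees is assumed.

## 3. Preliminaries

### 3.1. The Lamperti transform

We use the following classical facts [20, 22]. Let $W$ be a Brownian motion from $\delta>0$. The equation
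$$I(t)=\sigma^2\int_0^tW(I(s))\,ds\tag{3}$$
has a unique nondecreasing solution. It is the inverse of $u\mapsto\sigma^{-2}\int_0^u dv/W(v)$, frozen at the first zero of $W$. The process $W\circ I$ is Feller's diffusion.

For $\mathbf N$-almost every excursion, $1/\mathbf e$ is integrable over its lifetime, and the same recipe defines $Y$. Uniqueness now fails, since every delay of this solution is another solution. Under $\mathbf N$, the process $Y$ is an excursion of Feller's diffusion, with
$$\mathbf N(Y(t)\in dy)=\Big(\frac{2}{\sigma^2t}\Big)^2e^{-2y/(\sigma^2t)}\,dy,\qquad y>0.\tag{4}$$

### 3.2. Percolation estimates

Let $\Delta$ be the degree of the lattice and $e_1$ the first unit vector. Unless indicated otherwise, constants $C,c$ depend only on the lattice. Put
$$g(x)=(1+|x|)^{2-d},\qquad G(x)=(1+|x|)^{4-d},\qquad\tau_n(x)=\mathbb P(\ell(x)\le n).$$
Since $d>6$, the usual convolution bounds [13, Proposition 1.7] give
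$$g*g\le CG,\qquad (g*G)(x)\le C(1+|x|)^{-1},\qquad g*(gG)\le Cg.\tag{5}$$
In particular the triangle condition holds. By [19],
$$\sum_x\tau_n(x)\le Cn,\qquad \mathbb P(Z_n>0)\le C/n\qquad(n\ge1),\tag{6}$$
and the second bound holds uniformly over percolation on subgraphs. This gives condition (d). We also use the Harris and BK inequalities, and the fact that $\sum_x\tau(x)=\infty$ [1].

### 3.3. The breadth-first tree and dominated laws

Order the $\Delta$ possible steps. Order paths from a given vertex first by length and then lexicographically by their steps. The *geodesic* $\gamma_x$ is the first open path from $0$ to $x$. Subpaths of geodesics are geodesics, so these paths form a tree $T$ with generations $S_r$.

We write $y_{-i}$ for the ancestor $i$ generations above $y$. The subtree of descendants of $y$, viewed as a set of step sequences, is $T(y)$, and its $m$th generation is $T(y)_m$.

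For a self-avoiding path $\gamma$ from $0$, let $D_\gamma$ be the event that $\gamma$ becomes a geodesic when its edges are opened. This event is decreasing and does not depend on the edges of $\gamma$. We have $\{\gamma\in T\}=\{\gamma\text{ open}\}\cap D_\gamma$.

Call a law $\nu$ on configurations *dominated* if each edge has conditional probability at most $p$ of being open, given all other edges. Percolation on a subgraph is an example. Revealing edges one at a time shows that such a law is stochastically smaller than $\mathbb P$.

The class is preserved by conditioning on the states of finitely many edges and then closing them. It is also preserved by conditioning on a decreasing event, which can only lower the conditional odds of an edge being open.

Let $\Gamma$ be a finite union of geodesics. We call $z$ an *offshoot at $b\in\Gamma$ of depth $i$* if $b$ is the last vertex of $\gamma_z$ in $\Gamma$ and $\ell(z)=\ell(b)+i$.

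**Lemma 5.** *Under a dominated law, condition on $\Gamma\subset T$ and close the edges of $\Gamma$. The resulting law is dominated, and each offshoot at $b$ of depth $i$ is at distance $i$ from $b$ in the resulting configuration. In particular, $z$ is an offshoot at $b$ with conditional probability at most $\tau(z-b)$.*

*Proof.* The conditioning says that $\Gamma$ is open and that a decreasing event of the other edges occurs. The part of $\gamma_z$ after $b$ is a geodesic and uses no edge of $\Gamma$. ∎

## 4. Proof of Theorem 4

By Cauchy–Schwarz and (d), $1=(\mathbb EM_r)^2\le (C/r)\,\mathbb EM_r^2$. By (b), $\mathbb EM_r^2=1+\mathbb EV_r=\sigma^2r+o(r)$. Hence $\sigma>0$.

Fix $\delta>0$, and set
$$\kappa=\inf\{k:X_k\ge\delta n\},\qquad \rho=\inf\{r:N_r\ge\kappa\},\qquad E_\delta=\{\kappa<\infty\}.$$
Optional stopping gives $\mathbb P(E_\delta)\sim1/(\delta n)$ and $\mathbb E[X]_\kappa\le\delta n+O(1)$. Let $R_r=V_{r+1}-V_r-\sigma^2M_r$, so that $\sum_{r\le m}\mathbb E|R_r|=o(m)$.

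*The delay is small.* Treating the term $r=\rho-1$ separately, we have
$$\sigma^2\sum_{r\le m}M_r1_{\{\rho>r\}}\le[X]_\kappa+\sum_{r\le m}|R_r|+\sigma^2\delta n1_{E_\delta}.$$
The sequence $u_r=\mathbb E[M_r;\rho>r]$ is nonincreasing, so $\sigma^2mu_m\le\delta n+O(1)+o(m)$. The maximal inequality gives $\mathbb P(m<\rho<\infty)\le u_m/(\delta n)$. Thus for every $\varepsilon>0$,
$$\limsup_n\mathbb P(\rho>\varepsilon n\mid E_\delta)\le\delta/(\sigma^2\varepsilon).\tag{7}$$

*The profile after the delay.* Condition on $E_\delta$. After the tree is exhausted, continue $X$ as a simple random walk. Let $nW_n(u)$ be its value at the first $k$ with $[X]_k-[X]_\kappa>n^2u$. This martingale $W_n$ has vanishing jumps, and its quadratic variation tends to $u$. So it converges to a Brownian motion $W$ from $\delta$ [10, Theorem 7.1.4].

Put $I_n(t)=n^{-2}(V_{\rho+\lfloor nt\rfloor}-[X]_\kappa)$. By (7), $\rho/n$ is tight. Also $\mathbb E[\sum_{r\le tn}|R_r|\mid E_\delta]=o(n^2)$ for each $t$, and $0\le n^2I_n(0)\le\sigma^2\delta n+|R_{\rho-1}|$. Therefore
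$$n^{-1}M_{\rho+\lfloor nt\rfloor}=W_n(I_n(t))+o(1),\qquad I_n(t)=\sigma^2\int_0^tW_n(I_n(s))\,ds+o(1),$$
locally uniformly in probability.

Since $\sup_rM_r/n$ is tight, $I_n$ is tight with continuous limits. Every limit of $(W_n,I_n)$ solves (3). Hence $n^{-1}M_{\rho+\lfloor n\cdot\rfloor}$ converges to $W\circ I$, jointly with $W_n$.

*Removing the delay.* Let $\eta>\delta$. On $E_\delta$ we have $\mathbb P(E_\eta\mid\mathcal G_\kappa)=\delta/\eta+o(1)$ uniformly, so (7) also holds given $E_\eta$. Under this conditioning, $W$ is conditioned to hit $\eta$ before $0$. By the Markov property of $\mathbf N$, the process $W\circ I$ then has the law of $Y$ after its first visit to $\delta$, under $\mathbf N(\cdot\mid\max\mathbf e>\eta)$.

Now let $\delta\to0$. The time of that visit tends to $0$, the delay $\rho/n$ is small by (7), and $M_r<\delta n$ for $r<\rho$. So, given $E_\eta$, the process $n^{-1}M_{\lfloor n\cdot\rfloor}$ converges to $Y$ under $\mathbf N(\cdot\mid\max\mathbf e>\eta)$.

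This holds for every $\eta$, and (c) lets us replace $AM$ by $Z$. By (d), survival beyond generation $tn$ has probability at most $C/(tn)$, so the maxima converge jointly with the paths. This proves (2).

*Survival.* By (2) and (4), $\liminf n\mathbb P(Z_n>0)\ge2/\sigma^2$. For $t<1$ and $r=\lfloor tn\rfloor$, condition (d) gives
$$n\mathbb P(Z_n>0)\le n\mathbb P(Z_r>\varepsilon n)+\frac{C}{1-t}\,\mathbb E[Z_r;Z_r\le\varepsilon n].$$
By (a), $\mathbb EZ_r\to A=\mathbf N[AY(t)]$. So by (2) and Fatou's lemma, the last expectation has limsup at most $\mathbf N[AY(t);AY(t)\le\varepsilon]$. Letting $\varepsilon\to0$ and then $t\to1$ finishes the proof. ∎

## 5. The Percolation Model

### 5.1. The breadth-first walk

A path is *off* a vertex set $U$ if all its vertices, except possibly the first, lie outside $U$. Let $\ell_U(Q,x)$ be the least length of an open path off $U$ from $Q$ to $x$. For $0<\lambda<1$, put $\chi(\lambda)=\sum_r\lambda^r\mathbb EZ_r$, which diverges as $\lambda\uparrow1$. For finite $U$ and $Q$ define
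$$\operatorname{Cap}(U,Q)=\lim_{\lambda\uparrow1}\frac1{\chi(\lambda)}\,\mathbb E\sum_x\lambda^{\ell_U(Q,x)}.$$
The ratios lie in $[0,|Q|]$. Here and below, $\lambda\uparrow1$ along a fixed sequence, chosen by diagonalisation so that the countably many limits we use exist.

Explore $T$ in the order of the geodesics. The state consists of the discovered set $U$ and the queue $Q$, both initially $\{0\}$. A step reveals all edges at the first vertex $y\in Q$. The children of $y$ form the set $\mathcal N$ of vertices outside $U$ joined to $y$ by an open edge. The new state is $(U\cup\mathcal N,\,Q_-\cup\mathcal N)$, where $Q_-=Q\setminus\{y\}$.

Let $X_k$ be the capacity of the state after $k$ steps. Then $X_0=1$, and $\mathcal F_r$ records the edges touching $B_{r-1}$. Moreover,
$$M_r=\operatorname{Cap}(B_r,S_r)=\lim_{\lambda\uparrow1}\frac1{\chi(\lambda)}\sum_m\lambda^m\,\mathbb E[Z_{r+m}\mid\mathcal F_r].\tag{8}$$

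**Lemma 6.** *The walk $X$ has increments bounded by $\Delta$. It is a martingale under $\mathbb P$ and a supermartingale under every dominated law.*

*Proof.* For $x\notin U$, a step lowers the distance from the queue to $x$ by $0$ or $1$. Since $\lambda\to1$ and $\chi(\lambda)\to\infty$, the old capacity is the $\mathbb P$-average of the new one. The new capacity equals $\operatorname{Cap}(U,Q_-\cup\mathcal N)$. This is increasing in $\mathcal N$, and it exceeds $\operatorname{Cap}(U,Q_-)$ by at most $|\mathcal N|$. ∎

In particular, $\mathbb EZ_r\ge\mathbb EM_r=1$ and $\chi(\lambda)\ge1/(1-\lambda)$.

Let $\chi_{\mathcal C}(u)$ be the analogue of $\chi(\lambda)$ for the root $u$ in the lattice with a vertex set $\mathcal C$ deleted. If the segment $u,u+e_1,\dots,u+je_1$ avoids $\mathcal C$, then
$$\chi_{\mathcal C}(u)\ge(p\lambda)^j\chi(\lambda)\Big(1-\sum_{z\in\mathcal C}\tau(z-u-je_1)\Big).\tag{9}$$
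Indeed, Harris's inequality lets us open the segment. By BK, geodesics from its end that pass through $z$ contribute at most $\tau(z-u-je_1)\chi(\lambda)$.

### 5.2. Bounding the spheres

Set $\theta=36/35$. All that matters later is that $\theta>1$.

**Lemma 7.** *For every dominated $\nu$, every $j\ge1$, every $I\subset[j,2j]$ and every $v\in\mathbb Z^d$,*
$$\mathbb E_\nu\sum_{\ell(y)\in I}G(y-v)\le Cj^{-\theta}\big(1+\mathbb E_\nu\#\{y:\ell(y)\in I\}\big).$$

*Proof.* We first show that $\nu(\ell(y)\in I)\le Cj^{-12/5}$. It suffices to bound the $\mathbb P$-probability of an open self-avoiding path from $0$ to $y$ with length in $[j,2j]$. We may assume that $j$ is large. Put $s=j^{12/25}$.

Suppose at least $j/2$ vertices of the path are within distance $s$ of $y$. Counting $60$-tuples of them and using BK bounds the probability by $C(s^2/j)^{60}=Cj^{-12/5}$.

Otherwise at least $j/2$ vertices are farther away. By BK and (6), this has probability at most
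$$\frac2j\sum_{|z-y|>s}\tau_{2j}(z)\tau(y-z)\le Cs^{-5}=Cj^{-12/5}.$$

Now split the sum at $|y-v|=R:=j^{12/35}$. The near part has mean at most $CR^4j^{-12/5}=Cj^{-\theta}$. In the far part, $G\le R^{-3}=j^{-\theta}$. ∎

**Lemma 8.** *Let $Q\subset U$ be finite, and put $\mathcal C=U\cup\{x:\ell_U(Q,x)<\infty\}$. For integers $K,n\ge1$,*
$$\mathbb E\#\{x:1\le\ell_U(Q,x)\le n\}\le C_Kn\operatorname{Cap}(U,Q)+C|Q|\Big(\frac nK+K\Big)+C_K\sum_{t\in Q}\sum_z\mathbb P(z\in\mathcal C)(\tau_n*\tau)(z-t).$$

*Proof.* Write $\ell'=\ell_U(Q,\cdot)$. For $x$ with $1\le\ell'(x)\le n$, let $\Sigma_x=\{x,x+e_1,\dots,x+Ke_1\}$ and
$$\Theta_x=\sum_{z\in\mathcal C}\tau(z-x-Ke_1)+\#\{z\in\Sigma_x\cap\mathcal C:z\in U\text{ or }\ell'(z)>2n\}.$$
If $\Theta_x<1$, the last vertex $u$ of $\Sigma_x$ in $\mathcal C$ satisfies $1\le\ell'(u)\le2n$ and $u+e_1\notin\mathcal C$. Call any vertex $u$ with these two properties *exposed*. Each exposed vertex arises from at most $K$ vertices $x$. So (9) gives
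$$(p\lambda)^K\chi(\lambda)\sum_x(1-\Theta_x)\le K\sum_{u\text{ exposed}}\chi_{\mathcal C}(u+e_1).$$

Given $\mathcal C$ and the edges touching it, the other edges are independent with parameter $p$. Suppose $u$ is exposed, and $v$ is at distance $i$ from $u+e_1$ outside $\mathcal C$. Opening $\{u,u+e_1\}$ makes this edge pivotal for $\ell'(v)<\infty$, and gives $\ell'(v)\le 2n+1+i$. Given $v$ and the new configuration, there are at most $2n$ choices of $u$, since all of them lie on one shortest path. Hence
$$\mathbb E\sum_{u\text{ exposed}}\chi_{\mathcal C}(u+e_1)\le\frac{2n}{p\lambda^{2n+1}}\,\mathbb E\sum_v\lambda^{\ell'(v)}.$$
Letting $\lambda\uparrow1$ yields $\mathbb E\sum_x(1-\Theta_x)\le C_Kn\operatorname{Cap}(U,Q)$.

It remains to bound $\mathbb E\sum_x\Theta_x$. Given $x$ and $z\in\mathcal C$, fix a shortest path off $U$ from $Q$ to $x$, starting at $t$. There are two cases.

Suppose that $z\in U$, or that $z$ is reached from $Q$ off $U$ without using edges of this path. By BK, this has probability at most $\tau_n(x-t)\mathbb P(z\in\mathcal C)$. The weight of $z$ in $\Theta_x$ is at most $C_K\tau(z-x)$ by Harris's inequality. This gives the last term.

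Otherwise some $b$ on the path has disjoint connections to $t$, $x$ and $z$. The first has at most $n$ steps. If $\ell'(z)>2n$, the third has more than $n$ steps, and such a self-avoiding connection has probability at most $(\tau*\tau)(z-b)/n$. By (5) and (6), this case contributes at most
$$C|Q|\,n\Big(\tau^{*3}(Ke_1)+\frac{K+1}{n}\sup\tau^{*3}\Big)\le C|Q|\Big(\frac nK+K\Big).\qquad∎$$

**Proposition 9.** *With suprema taken over dominated laws,*
$$a:=\sup_{\nu,r}\mathbb E_\nu Z_r<\infty,\qquad\beta_j:=\sup_{\nu,v}\mathbb E_\nu\sum_{y\in S_j}G(y-v)\le C(1+j)^{-\theta}.$$

*Proof.* By Lemma 7 it suffices to bound $a$. We find $\alpha$ and $n$ such that, for all $r\in\mathbb Z$ and all dominated $\nu$,
$$\mathbb E_\nu\#\{y:r\le\ell(y)<r+n\}\le\alpha n.\tag{10}$$
For $r<n$ this follows from (6), provided $\alpha$ exceeds a constant $C_0$. Let $r\ge n$, and assume (10) for all smaller values.

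For $s\in I=[r-n,r)$, condition on $\mathcal F_s$. Use stochastic domination and Lemma 8, with state $(B_s,S_s)$ and radius $2n$. The capacity has mean at most $1$ by Lemma 6.

For the last term of Lemma 8, condition on $\gamma_t$, keep the edges recorded by $\mathcal F_s$, and resample the others from $\mathbb P$. Off $\gamma_t$, sequential revealing shows that this configuration is stochastically smaller than $\mathbb P$. So $z\in\mathcal C$ has conditional probability at most $\sum_{b\in\gamma_t}\tau(z-b)$. Averaging over $s\in I$ bounds the left side of (10) by
$$C_Kn+C\alpha\Big(\frac nK+K\Big)+\frac{C_K}n\,\mathbb E_\nu\sum_{\ell(t)\in I}\sum_{b\in\gamma_t}(\tau_{2n}*G)(t-b).$$

Now condition on $\gamma_b$ and use Lemma 5. The vertices $b$ with $r-2n\le\ell(b)<r$ number at most $2\alpha n$ on average. Each contributes at most
$$\sum_x\tau_{2n}(x)(\tau*G)(x)\le C\sum_x\frac{\tau_{2n}(x)}{1+|x|}\le C\sqrt n,$$
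where we use (1) for $|x|\le\sqrt n$ and (6) elsewhere.

For $k\ge1$, the vertices $b$ with $r-(k+2)n\le\ell(b)<r-(k+1)n$ number at most $\alpha n$ on average. The depth of $t$ below such a $b$ ranges over an interval $[j,j+n)$ with $kn<j<r$. By Lemma 7 and the induction hypothesis, each $b$ contributes at most $Cn(kn)^{-\theta}(1+\alpha n)$.

Thus the left side of (10), divided by $n$, is at most
$$C_K+\alpha\Big(\frac CK+\frac{CK}n+C_Kn^{-1/2}+C_K(1+\alpha)n^{1-\theta}\Big).$$
Choose $K\ge4C$, then $\alpha=\max(C_0,2C_K)$, and then $n$ so large that the bracket is at most $1/2$. This closes the induction. ∎

We record three consequences, valid for all dominated laws. First, adding geodesics one at a time with Lemma 5 gives
$$\mathbb E_\nu Z_r^k\le C_k(r+1)^{k-1}.\tag{11}$$

Second, conditioning on the geodesic to the last marked vertex gives, for $f\ge0$,
$$\mathbb E_\nu\sum_{x\in S_m}\sum_{b\in\gamma_x}f(b)\le a\sum_b\tau(b)f(b),\qquad \mathbb E_\nu\sum_{x\in S_m}\sum_{b\preceq b'\in\gamma_x}f(b,b')\le a\sum_{b,b'}\tau(b)\tau(b'-b)f(b,b').\tag{12}$$
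Here $b\preceq b'$ means that $b$ is an ancestor of $b'$ or equals it.

Third, a typical vertex interacts little with its distant relatives. Seen from $y\in S_r$, a vertex $z\in T$ has *age* $i$ if its last common ancestor with $y$ is $y_{-i}$. Put
$$\psi(y,z)=g(z-y)1_{\{\ell(z)\le r+1\}}+G(z-y)1_{\{\ell(z)\in\{r,r+1\}\}},$$
$$\Phi^i(y)=\sum_{z\text{ of age }i}\psi(y,z),\qquad\Phi_L(y)=\sum_{i>L}\Phi^i(y).$$
Lemma 5, Proposition 9 and (5) give, for $1\le i\le r$,
$$\mathbb E_\nu[\Phi^i(y)\mid\gamma_y]\le CG(y-y_{-i})+Ci^{-\theta},\qquad\mathbb E_\nu\sum_{y\in S_r}\Phi^i(y)\le Ci^{-\theta}.\tag{13}$$

The first bound remains true if we also condition on the states of any edges touching $\gamma_y$. Indeed, after leaving $\gamma_y$, the geodesic to an offshoot uses such an edge only in its first step. So we may close these edges and apply the same argument from each neighbour of $y_{-i}$.

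### 5.3. Locality

Fix $y$, a vertex set $U$, and a finite set $Q\not\ni y$. Consider the geodesics off $U$ of length $m$ from $y$. Mark each one, with endpoint $x$, by the list of pairs $(t,\ell_U(t,x))$ over those $t\in Q$ for which this distance is finite. Let $\mathcal P_m(y;U,Q)$ be the set of marked paths.

If $y\in S_r$, then $\mathcal P_m(y;B_r,S_r\setminus\{y\})$ and the order on $S_r$ determine $T(y)_m$. A path belongs to $T(y)_m$ exactly when no source in its list is closer, or equally close and earlier than $y$.

**Lemma 10.** *For all $m,U,U'$ and $Q'\subset Q$,*
$$\mathbb E\,|\mathcal P_m(y;U,Q)\,\triangle\,\mathcal P_m(y;U',Q')|\le C\sum_{t\in Q\setminus Q'}G(t-y)+C\sum_{z\in U\triangle U'}\ \sum_{t\in Q'\cup\{y\}}g(z-t).$$

*Proof.* Geodesics off $U$ from $y$ form the breadth-first tree of a dominated law, so (12) applies to them. Given that $\xi$ is such a geodesic, the other edges are stochastically smaller than $\mathbb P$. The left side is at most $2a$, so we may assume that $U\triangle U'$ misses $Q'\cup\{y\}$.

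First replace $Q$ by $Q'$. The mark of $\xi$ changes only if some $t\in Q\setminus Q'$ is joined to $\xi$ without using its edges. For each $t$ this has conditional probability at most $\sum_{b\in\xi}\tau(t-b)$. Now (12) and (5) give the first term.

Next replace $U$ by $U'$. By symmetry it suffices to count marked paths $\xi$ for $U$ that are not marked paths for $U'$. Those containing a given $z\in U\triangle U'$ number at most $a\tau(z-y)$ on average.

For any other such $\xi$, some geodesic from a vertex of $Q'\cup\{y\}$ to the endpoint of $\xi$, off $U$ or off $U'$, passes through a vertex $z\in U\triangle U'$. Follow it from $z$ in both directions until it meets $\xi$ or ends. By BK, the conditional probability of these two connections is at most
$$\sum_{b'\in\xi}\tau(z-b')\Big(\sum_{b\in\xi}\tau(z-b)+\sum_{t\in Q'}\tau(z-t)\Big).$$
By (12), summing over $\xi$ gives at most $C(g*(gG))(z-y)+CG(z-y)\sum_{t\in Q'}g(z-t)$. Apply (5). ∎

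A *local function* $\varphi$ is a function of the first $L$ generations of a tree of step sequences, for some $L$. Put $Z^\varphi_m=\sum_{x\in S_m}\varphi(T(x))$, and write $Z_m^\varphi(T')$ for the same sum in another tree $T'$.

**Lemma 11.** *With $R=m+L+1$,*
$$\mathbb P\big(|Z^\varphi_{r+m}-\mathbb E[Z^\varphi_{r+m}\mid\mathcal F_r]|>u\mid\mathcal F_r\big)\le2\exp\Big(-\frac{cu^2}{R^{3d}\|\varphi\|_\infty^2Z_r}\Big).$$
*Also, $\mathbb P(|M_{r+m}-M_r|>u\mid\mathcal F_r)\le2\exp(-c_mu^2/Z_r)$.*

*Proof.* Given $\mathcal F_r$, the first variable depends on at most $CR^dZ_r$ independent edges. Up to generation $r+R$, changing one of them alters only geodesics ending within $R$ steps of it. So it changes the sum by at most $CR^d\|\varphi\|_\infty$, and the bounded differences inequality applies. The second bound is Azuma's inequality, since $N_{r+m}-N_r\le C_mZ_r$. ∎

### 5.4. Regeneration

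Fix $K\ge2$. A time $i\ge K$ is *straight* for a path $\gamma$ if the last $K$ steps up to time $i$ all equal $e_1$ and
$$\sum_{j<i-K}G(\gamma(j)-\gamma(i))\le1/K.$$
This depends only on $\gamma[0,i]$. A vertex $y$ is *regenerative* if $\ell(y)$ is straight for $\gamma_y$, and all edges at $y_{-1},\dots,y_{-K}$ that are not on $\gamma_y$ are closed. For $y\in S_s$, this is determined by $\mathcal F_s$.

**Lemma 12.** *Given $K$ and $\varepsilon>0$, there is $H$ with the following property. For all $r\ge0$ and $m\ge H$, the expected number of $x\in S_{r+m}$ such that $\gamma_x$ has no regenerative vertex in generations $[r,r+H]$ is at most $\varepsilon$.*

*Proof.* Give each path $\gamma$ the weight $\mathbb P(\gamma\in T)$. Paths of a given length have total weight at most $a$. Call a path of length $r+H$ *bad* if it has no straight time in $[r,r+H]$. We first show that for large $H$, uniformly in $r$, bad paths have total weight at most $\varepsilon$.

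*Regular times.* Let $\Box_i=\gamma(i)+[-R,R]^d$. Call $i\in[r+L,r+H-L]$ *regular* if the following hold:

1. $\sum_{j<i,\ \gamma(j)\notin\Box_i}G(\gamma(j)-\gamma(i))\le1/(2K)$;
2. $\gamma(j)\notin\Box_i$ whenever $|j-i|\ge L$;
3. $\sum_{j\le i\le j'}\tau(\gamma(j')-\gamma(j))\le L$.

By Lemma 5, the weighted sum of $G(\gamma(j)-\gamma(i))$ over all paths is at most $a^2\beta_{|j-i|}$. By Markov's inequality, conditions 1 and 2 fail on sets of weight at most $CKR^{1-\theta}$ and $CR^{d-4}L^{1-\theta}$ respectively.

For condition 3, fix $\gamma[0,i]$ and sum over continuations using (12). This gives at most $C\sum_{j\le i}G(\gamma(j)-\gamma(i))$, whose weighted sum is bounded. So condition 3 fails on weight at most $C/L$.

Choose $R$ large, and then $L$ large, so that each $i$ is irregular on weight at most $\varepsilon/2$.

*Inserting a straight time.* Let $\gamma$ be bad and $i$ regular. Let $i_1<i_2$ be the first and last visits of $\gamma$ to $\Box_i$. Replace $\gamma[i_1,i_2]$ by a self-avoiding nearest-neighbour path in $\Box_i$ with the same endpoints and at most $CR$ steps. We require that it meet the concentric box of radius $\lfloor R/2\rfloor$ exactly in the central axis, traversed in direction $e_1$. This is possible for large $R$, since $d\ge3$ and both endpoints are within bounded distance of the boundary of $\Box_i$.

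The new path $\gamma'$ is self-avoiding. At the centre of the box, the sum in the definition of a straight time is at most
$$\frac1{2K}+CR\cdot R^{-3}+\sum_{j>K}(1+j)^{-3}\le\frac1K$$
for large $R$. So the first straight time of $\gamma'$ from $r$ onwards lies in $(i_1,i_1+CR]$. This locates $i$ up to a bounded error. Each $\gamma'$ therefore arises from at most $C_{R,L}$ pairs $(\gamma,i)$.

*Comparing weights.* Suppose $D_{\gamma'}$ fails, and open the edges of $\gamma'$. Among the vertices $\gamma'(j')$ whose geodesic is not $\gamma'[0,j']$, choose one closest to the root. Let $\gamma'(j)$ be the previous vertex of $\gamma'$ on its geodesic. By minimality, the geodesic begins with $\gamma'[0,j]$, and so $j<j'$. Its remainder is an open path that uses no edge of $\gamma'$ and precedes $\gamma'[j,j']$.

On $D_\gamma$, the ends of this remainder cannot both lie in $\gamma[0,i_1]$, or both in $\gamma[i_2,r+H]$. Harris's inequality therefore gives
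$$\mathbb P(D_{\gamma'})\ge\mathbb P(D_\gamma)\prod(1-\tau(x-x')),$$
where the product runs over pairs of distinct vertices of $\gamma'$ not lying in the same one of these two pieces.

Each factor is at least $(1-p)^\Delta$. Condition 3, together with $\tau(x-x')\le C_R\tau(\gamma(i)-x')$ for $x\in\Box_i$, bounds $\sum\tau(x-x')$ by $C_{R,L}$. The lengths of $\gamma$ and $\gamma'$ differ by at most $C_{R,L}$. Hence $\gamma'$ has at least $c_{R,L}$ times the weight of $\gamma$.

If bad paths have total weight $b$, summing over pairs $(\gamma,i)$ now gives $(H-2L)(b-\varepsilon/2)\le C_{R,L}$. Thus $b\le\varepsilon$ for large $H$.

*Closing the side edges.* Apply this result to $J$ consecutive disjoint intervals, with $\varepsilon/(Ja)$ in place of $\varepsilon$. Apart from a set of weight $\varepsilon$, paths through these intervals have at least $J$ straight times in them. Each such time requires a set of at most $K\Delta$ edges to be closed, and each edge belongs to at most $2K$ of these sets. So at least $J/(2K^2\Delta)$ of the sets can be chosen disjoint.

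By Lemma 5, each chosen set is closed with conditional probability at least $(1-p)^{K\Delta}$, given the path and the earlier sets. For large $J$, paths without a regenerative vertex in these intervals thus have expected number at most $2\varepsilon$. Passing to a later generation multiplies this by at most $a$. Since $\varepsilon$ is arbitrary, the lemma follows. ∎

Let $\Lambda=\{-e_1,-2e_1,\dots\}$, and let $T^\circ$ be the tree of geodesics from $0$ off $\Lambda$. Put $v^\varphi_m=\mathbb EZ^\varphi_m(T^\circ)$ and $v_m=v^1_m$. These sequences are bounded by Proposition 9. By (9) with $\mathcal C=\Lambda$ and $j$ large,
$$w:=\lim_{\lambda\uparrow1}\chi(\lambda)^{-1}\sum_m\lambda^mv_m>0.$$

**Proposition 13.** *Let $\varphi$ be local and $\varepsilon>0$. There is $H$ such that for every $r$ there are $\mathcal F_r$-measurable weights $f_{y,k}\ge0$, for $y\in S_r$ and $0\le k\le H$, with the following properties. Their sum $F_r$ satisfies $\mathbb EF_r\le2/w$ and $\mathbb E|M_r-wF_r|\le\varepsilon$. For all $m\ge H$,*
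$$\mathbb E\sum_{y\in S_r}\Big|\mathbb E[Z^\varphi_m(T(y))\mid\mathcal F_r]-\sum_kf_{y,k}v^\varphi_{m-k}\Big|\le\varepsilon,\tag{14}$$
*and the same holds with $1$ in place of $\varphi$.*

*Proof.* Let $\mathcal L$ be the set of regenerative vertices in generations $[r,r+H]$ with no strict ancestor of this kind. Let $f_{y,k}$ be the conditional mean, given $\mathcal F_r$, of the number of members of $\mathcal L$ at depth $k$ below $y$.

For $x\in\mathcal L\cap S_s$, resample the edges recorded by $\mathcal F_s$. Let $T^\circ(x)$ be the tree of geodesics from $x$ off $x+\Lambda$ in the resampled configuration. Given $\mathcal F_s$, it has the law of $T^\circ$.

Apply Lemma 10 with $U=B_s$, $Q=S_s\setminus\{x\}$, $U'=\{x\}\cup(x+\Lambda)$ and $Q'=\emptyset$. Every vertex of $B_s$ other than $x,x_{-1},\dots,x_{-K}$ has age greater than $K$. So the resulting bound is at most $C\Phi_K(x)+CK^{3-d}$.

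The event $x\in\mathcal L$ is determined by $\gamma_x$ and the edges touching $\gamma_x\setminus\{x\}$. Conditionally on these, (13) and straightness show that for every $j$, the mean of $|T(x)_j\triangle T^\circ(x)_j|$ is at most $CK^{1-\theta}$. In particular,
$$\mathbb EZ_{r+m}\ge\mathbb E\sum_{y,k}f_{y,k}\,(v_{m-k}-CK^{1-\theta}).$$
Taking the means in (8) gives $1\ge(w-CK^{1-\theta})\,\mathbb EF_r$. For large $K$ we get $\mathbb EF_r\le2/w$, whatever the value of $H$.

If $\varphi$ depends on $L$ generations, then
$$|Z_j^\varphi(T(x))-Z_j^\varphi(T^\circ(x))|\le2\|\varphi\|_\infty\sum_{i=j}^{j+L}|T(x)_i\triangle T^\circ(x)_i|.$$
So replacing $T(x)$ by $T^\circ(x)$ for all $x\in\mathcal L$ costs at most $C_\varphi K^{1-\theta}$ in (14). Choose $K$ to make this small. Then choose $H$ by Lemma 12, so that vertices not descended from $\mathcal L$ also contribute little. This proves (14).

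Finally, (14) for the function $1$, together with (8) and Fatou's lemma, gives $\mathbb E|M_r-wF_r|\le\varepsilon$. ∎

### 5.5. Laws of large numbers for one generation

**Proposition 14.** *For each local $\varphi$ there is a constant $A_\varphi$ with $\mathbb E|Z_r^\varphi-A_\varphi M_r|\to0$.*

*Proof.* We first derive an approximate renewal equation. Let $O_J$ be the event that the segment from $0$ to $Je_1$ is open and all other edges at $0,\dots,(J-1)e_1$ are closed. Then $\mathbb P(O_{J+1}\mid O_J)\ge q:=p(1-p)^\Delta$. By Lemma 10,
$$\big|\mathbb E[Z^\varphi_{J+m}\mid O_J]-v^\varphi_m\big|\le C_\varphi J^{3-d}\quad\text{for all }m.\tag{15}$$

Fix a large $J$, and split $O_J$ into $O_{J+1}$ and the rest. Use (15) on the first part. On the second, use (14) with $r=J+1$ and an error much smaller than $\mathbb P(O_J)$. For each $\varepsilon>0$ this produces a finitely supported sequence $c_k\ge0$, with $c_1\ge q$, such that
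$$\Big|v^\varphi_m-\sum_{k\ge1}c_kv^\varphi_{m-k}\Big|\le\varepsilon$$
for all large $m$. The same inequality holds for $v_m$. Taking the means that define $w$ gives $|\sum_kc_k-1|\le\varepsilon/w$.

Let $\bar v=\limsup v_m^\varphi$, and suppose $v^\varphi_{m_i}\to\bar v$ with $m_i\to\infty$. The last display gives
$$q\big(\bar v-\liminf_iv^\varphi_{m_i-1}\big)\le\varepsilon(1+|\bar v|/w).$$
Since $q$ does not depend on $\varepsilon$, we get $v^\varphi_{m_i-1}\to\bar v$. By induction, $v^\varphi_{m_i-k}\to\bar v$ for every $k$.

Now fix $\varepsilon$, and take $H$ from Proposition 13. Choose $m\ge H$ with $|v^\varphi_{m-k}-\bar v|\le\varepsilon$ for all $k\le H$. With $A_\varphi=\bar v/w$, that proposition gives
$$\mathbb E\big|\mathbb E[Z^\varphi_{r+m}\mid\mathcal F_r]-A_\varphi M_r\big|\le C_\varphi\varepsilon\quad\text{for all }r.$$
By Lemma 11, replacing the two terms by $Z^\varphi_{r+m}$ and $A_\varphi M_{r+m}$ costs at most $C_{m,\varphi}\mathbb E\sqrt{Z_r}$. This tends to zero, since $\mathbb E\sqrt{Z_r}\le\sqrt{a\mathbb P(Z_r>0)}$. ∎

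This proves condition (a), with $A=A_1\ge1$. It also shows that $\mathbb E[Z_{r+m}\mid\mathcal F_r]\to AM_r$ as $m\to\infty$. By (15), the sequence $v_m$ therefore converges.

For $y\in S_r$, put $\mu_m(y)=\mathbb E[\,|T(y)_m|\mid\mathcal F_r]\le a$. By (14), this sequence is Cauchy on each atom of $\mathcal F_r$. Thus
$$\mu_m(y)\to\mu_\infty(y),\qquad\sum_{y\in S_r}\mu_\infty(y)=AM_r.\tag{16}$$

**Proposition 15.** *Condition (b) holds for some $\sigma\ge0$.*

*Proof.* Put $\partial(y;U,Q)=\operatorname{Cap}(U,Q\cup\{y\})-\operatorname{Cap}(U,Q)\in[0,1]$. In the sum defining this difference, a marked path in $\mathcal P_m(y;U,Q)$ contributes $(\lambda^m-\lambda^{m'})_+$, where $m'\le\infty$ is the least distance in its list. So the bound of Lemma 10 also bounds $|\partial(y;U,Q)-\partial(y;U',Q')|$.

When $y\in S_r$ is processed and has children $y_1,\dots,y_j$, the increment of $X$ is
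$$\sum_{i\le j}\partial\big(y_i;U,Q_-\cup\{y_1,\dots,y_{i-1}\}\big)-\partial(y;U,Q_-).$$
Let $r\ge L\ge L_0$. Keep only the members of $Q_-$ of age at most $L_0$ and the members of $U$ of age at most $L$. Call the resulting value $\delta_y$. Then $|\delta_y|\le\Delta$, and $\delta_y$ differs from the true increment by at most $C\Phi_{L_0}(y)+C_{L_0}\Phi_L(y)$.

The value $\delta_y$ is determined by the first $L+1$ generations of $T(y_{-L})$ and the position of $y$ in them. Hence $\sum_{y\in S_r}\delta_y^2=Z^\varphi_{r-L}$ for a local $\varphi\ge0$. By (13), choosing $L_0$ and then $L$ large gives $\mathbb E|V_{r+1}-V_r-Z^\varphi_{r-L}|\le\varepsilon$.

Proposition 14 and Lemma 11 now give $\limsup_r\mathbb E|V_{r+1}-V_r-A_\varphi M_r|\le\varepsilon$. Since $\mathbb EM_r=1$, the constants $A_\varphi$ are Cauchy as $\varepsilon\to0$. Their limit is $\sigma^2$. ∎

### 5.6. Uniformity over generations

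**Proposition 16.** *Condition (c) holds.*

*Proof.* Call an event *negligible* if its probability is $o(1/n)$, and put $Z^*=\max_{r\le n}Z_r$. By (11), the event $Z^*>n^{7/6}$ is negligible. We claim that for fixed $L$, outside a negligible event,
$$\sum_{y\in S_r}(\Phi_L(y)\wedge1)\le CL^{1-\theta}Z^*+o(n)\quad\text{for all }r\le n.\tag{17}$$
Put $c_0=1/(100d)$, $D=n^{c_0}$ and $J=n^{1-c_0}$.

*Ages up to $D$.* The sum $\sum_{y\in S_r}\Phi^i(y)$ equals $Z^{\varphi_i}_{r-i}$, where $\varphi_i$ depends on $i+1$ generations and $\|\varphi_i\|_\infty\le Ci^{2d}$. Applying (13) to the unrevealed edges, from each vertex of $S_{r-i}$, bounds its mean given $\mathcal F_{r-i}$ by $Ci^{-\theta}Z_{r-i}$.

By Lemma 11, outside a negligible event it exceeds this bound by at most $n^{2/3}$, simultaneously for all $r\le n$ and $i\le D$. Summing over $L<i\le D$ gives a bound of the form (17).

*Ages above $D$.* Let $\Xi=\sum_{y\in S_r}(\Phi_D(y)\wedge1)$, and fix $k$. Condition on $\Gamma\subset T$, where $\Gamma$ is a union of at most $2k$ geodesics of length at most $r+1$. Each $y\in S_r$ is an offshoot at some $b\in\Gamma$, of some depth $j$.

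If $j\le J$, bound its term by $1$. These terms have total mean at most $C_kJ$.

If $j>J$, bound its term by the sum of $\psi(y,z)$ over $z$ of age greater than $D$. For fixed $b$, split this sum according to where $\gamma_z$ leaves $\Gamma\cup\gamma_y$.

- If it leaves on $\gamma_y$ after $b$, the total mean is at most $CD^{1-\theta}$, by Lemma 5 and (13).
- If it leaves at a given $b'\in\Gamma$, the total mean is at most $C\beta_j$. For the $g$-term, condition on $\gamma_y$ and sum over $z$ to get $CG(y-b')$, then sum over $y$. For the $G$-term, condition on $\gamma_z$ and sum over $y$ to get $\beta_j$. The mean number of these $z$ is at most $2a$.

Altogether, $\Xi$ is bounded by a weighted sum over at most two new geodesics, whose conditional mean is at most
$$C_k\big(J+nD^{1-\theta}+n^2J^{-\theta}\big)\le C_kn^{1-c_1}.$$
Here $c_1>0$ does not depend on $k$.

Apply this bound to the $k$ factors of $\Xi^k$ in turn, starting from $\Gamma=\{0\}$ and adding the new geodesics to $\Gamma$ each time. We obtain $\mathbb E\Xi^k\le C_kn^{k(1-c_1)}$. For large $k$, Markov's inequality shows that the event that $\Xi>n^{1-c_1/2}$ for some $r\le n$ is negligible. This proves (17).

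*Conclusion.* Let $y\in S_r$ with $r\ge L\ge L_0$. Let $\mu'_m(y)$ be $\mu_m(y)$ computed in the state formed by the descendants of $y_{-L}$ alone. Up to translation there are finitely many such states, and each occurs at generation $L$ with positive probability. By (16), $\mu'_m(y)$ converges uniformly over them.

Compare both states, by Lemma 10, with the one that keeps discovered vertices of age at most $L$ and queue vertices of age at most $L_0$. These comparisons are uniform in $m$, so
$$|\mu_m(y)-\mu_\infty(y)|\le\epsilon_{L,m}+C(\Phi_{L_0}(y)\wedge1)+C_{L_0}(\Phi_L(y)\wedge1),$$
where $\epsilon_{L,m}\to0$ as $m\to\infty$.

Sum over $y$ and use (16) and (17), choosing $L_0$, then $L$, then $m$ large. Use Lemma 11 to pass from generation $r$ to $r+m$; generations below $L+m$ have bounded size. For each $\varepsilon\in(0,1/2)$ we obtain, outside a negligible event,
$$\max_{r\le n}|Z_r-AM_r|\le\varepsilon(n+Z^*).$$
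This implies $Z^*\le n+2A\sup_rM_r$, so the right side is at most $2\varepsilon(n+A\sup_rM_r)$.

Since $\mathbb P(\sup_rM_r>bn)\le1/(bn)$ for every $b>0$, condition (c) follows for the range $r\le n$. Replacing $n$ by $tn$ gives it for $r\le tn$, for every fixed $t$. Beyond $tn$, both processes vanish except with probability at most $C/(tn)$. Let $t\to\infty$. ∎

### 5.7. Proofs of Theorems 1 and 2 and Corollary 3

Proposition 14 gives $\mathbb EZ_r\to A$, since $\mathbb EM_r=1$. Together with Proposition 9, this proves Theorem 1.

Propositions 14–16 and (6) verify the hypotheses of Theorem 4. This proves Theorem 2 and part 2 of Corollary 3. Part 1 is the convergence of total masses in (2).

For part 3, restrict (2) to $\{Z_n>\varepsilon n\}$, taking $\eta<\varepsilon$. By part 2 and (4), the remaining mass $n\mathbb P(0<Z_n\le\varepsilon n)$ converges to $\mathbf N(0<AY(1)\le\varepsilon)$, which vanishes as $\varepsilon\to0$. The exponential law is then (4).

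For $k=1$, part 4 is Theorem 1. For $k\ge2$, outcomes in which all $k$ factors are at most $\eta n$ contribute at most $a\eta^{k-1}$. The bound (11) for the $(k+1)$st moment gives uniform integrability of the rest, so (2) applies. ∎

## 6. Discussion

The lace expansion enters only through assumption (1). The constants $A$ and $\sigma$ are not explicit, and the argument gives no rate of convergence. We have not tracked the spatial positions of the infected individuals, so the $r$-point functions at nonzero Fourier variables are not covered.

We used the geometry of $\mathbb Z^d$ and the pointwise bound (1), notably in Lemmas 7 and 12. We therefore do not settle whether the triangle condition alone bounds spheres on a general transitive graph. Theorem 4 has no such restriction, and applies to any exploration with a capacity martingale satisfying its four conditions.
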